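\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout
\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cy}[1]{\bZ/{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}
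\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[The Finite Groups Acting Freely on $S^n\times S^n$]
{The Finite Groups Acting Freely and Homologically Trivially on $S^n\times S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group acts freely, smoothly and homologically trivially on some $S^n\times S^n$ if and only if it has rank at most two and contains no subgroup $\cy p\times\cy p$ whose normalizer permutes its $p+1$ subgroups of order $p$ transitively. In particular, every rank two group which is nilpotent or of odd order has such an action. We also construct free smooth actions of Blackburn's groups $B(k,\epsilon)$ on $S^{2pr-1}\times S^{2pr-1}$ for all $r\geq 1$. This disproves a conjecture of Hambleton and \"Unl\"u.
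\end{abstract}
\maketitle

\section*{Introduction}

The rank of a finite group $G$ is the largest rank of an elementary abelian subgroup. If $G$ acts freely on a product of two spheres, then $\rank G\leq 2$ (Conner \cite{conner}, Heller \cite{heller}). For spheres of equal dimension this condition is not sufficient. Oliver \cite{oliver} excluded $A_4$, and Okay and Yal\c c\i n \cite{okay-yalcin} excluded the groups $\mathrm{Qd}(p)=(\cy p)^2\rtimes SL_2(p)$. Hambleton and \"Unl\"u \cite{hu2} raised the following problem, with the standing assumption that all actions are trivial on integral homology.

\begin{question}
Which finite groups of rank two act freely and smoothly on $S^n\times S^n$ for some $n$?
\end{question}

We give a complete answer, under the same assumption. Call a subgroup $E\cong\cy p\times\cy p$ of $G$ \emph{transitive} if $N_G(E)$ acts transitively on the set of $p+1$ subgroups of order $p$ in $E$.

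\begin{thma}
The following conditions on a finite group $G$ are equivalent.
\begin{enumerate}
\item $G$ acts freely, smoothly and homologically trivially on $S^n\times S^n$, for some $n\geq 1$.
\item $G$ acts freely, cellularly and homologically trivially on a finite complex homotopy equivalent to $S^n\times S^n$, for some $n\geq 1$.
\item $\rank G\leq 2$, and $G$ has no transitive subgroup $\cy p\times \cy p$ for any prime $p$.
\end{enumerate}
If they hold, there is an integer $d\geq 1$ such that the action in \textup{(1)} exists for every positive $n\equiv -1 \pmod{2d}$.
\end{thma}

Here $S^n\times S^n$ has its standard smooth structure. The equivalence of (1) and (2) shows that Milnor's condition for free actions on one sphere has no analogue for $S^n\times S^n$.

If $G$ has no subgroup of index two, every free action on $S^n\times S^n$ is homologically trivial. Indeed, for $n$ even $|G|$ divides $4$, so $G=1$. For $n$ odd each element acts on $H_n$ by a matrix of finite order in $SL_2(\bZ)$, which has trace $2$ by the Lefschetz formula. Thus the group $(\cy 5)^2\rtimes SL_2(3)$, with $SL_2(3)$ transitive on non-zero vectors, has no free action on any $S^n\times S^n$, although it contains neither $A_4$ nor any $\mathrm{Qd}(p)$. On the other hand, groups of odd order and nilpotent groups have no transitive subgroups.

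\begin{cor}
A finite group which is nilpotent or of odd order acts freely and smoothly on some $S^n\times S^n$ if and only if its rank is at most two.
\end{cor}

For $p>3$, Blackburn \cite{blackburn} showed that a rank two $p$-group is metacyclic or is one of the groups
\begin{align*}
P(k)&=\la a,b,c\mid a^p=b^p=c^{p^{k-2}}=[a,c]=[b,c]=1,\ [a,b]=c^{p^{k-3}}\ra,\\
B(k,\epsilon)&=\la a,b,c\mid a^p=b^p=c^{p^{k-2}}=[b,c]=1,\ [a,c]=b,\ [a,b]=c^{\epsilon p^{k-3}}\ra,
\end{align*}
where $k\geq3$ and $k\geq 4$ respectively, and $\epsilon$ is $1$ or a quadratic non-residue mod $p$. The main theorem of \cite{hu2} gives free smooth actions on $S^{2p-1}\times S^{2p-1}$, $p$ odd, for the finite subgroups of a central extension $\Gamma$ of $\cy p\times\cy p$ by $S^1$. These are the subgroups of the groups $C\times P(k)$, with $C$ cyclic of order prime to $p$. It is conjectured there that, for $p>3$, a rank two $p$-group acting freely and smoothly on $S^{2pr-1}\times S^{2pr-1}$ is metacyclic or lies in $\Gamma$. The Corollary disproves this, and the next result shows that it fails for each $r$.

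\begin{thmb}
Let $P$ be a non-abelian $p$-group of rank two, with cyclic centre and an abelian subgroup of index $p$. Let $C$ be cyclic of order prime to $p$. Then $C\times P$ acts freely and smoothly on $S^{2pr-1}\times S^{2pr-1}$ for every $r\geq1$. For $p$ odd, this applies to all the groups $P(k)$ and $B(k,\epsilon)$.
\end{thmb}

The case $P=P(k)$, $r=1$ is the theorem of \cite{hu2}; our proof of Theorem B uses no surgery. For $p$ odd the list of dimensions is complete, since by Lewis \cite{lewis} a non-abelian $p$-group can act freely on $S^n\times S^n$ only if $2p$ divides $n+1$.

Smooth free actions on equidimensional products were also known for metacyclic groups \cite{lewis}, for products of two periodic groups (Hambleton \cite{hambleton}), and for odd order subgroups of the Lie group $G_2$ (Hambleton--\"Unl\"u \cite{hu1}). More was known when the two dimensions may differ. Every rank two $p$-group acts freely and smoothly on some $S^n\times S^m$, by Adem--Davis--\"Unl\"u \cite{adu} and \"Unl\"u--Yal\c c\i n \cite{unlu-yalcin}. Adem--Smith \cite{adem-smith} and Jackson \cite{jackson} constructed free actions on finite complexes $X\simeq S^n\times S^m$ for rank two groups not involving $\mathrm{Qd}(p)$, $p$ odd. Davis \cite{davis} made such actions smooth at the cost of a third sphere.

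\begin{rem}
We do not determine the least $n$ in Theorem A, and we do not classify the groups with homologically non-trivial free actions.
\end{rem}

Representations are unitary, and $S(V)$ is the unit sphere of a representation or vector bundle $V$. A virtual representation is \emph{genuine} on a subgroup if its restriction is the class of a representation.

\section{An overview of the proof}

The implication (1)$\Rightarrow$(2) follows by triangulating the orbit space. We prove (2)$\Rightarrow$(3) in Section \ref{sec:nec}, by extending Oliver's Steenrod algebra argument for $A_4$. The proof of (3)$\Rightarrow$(1) follows the outline used by Madsen, Thomas and Wall \cite{mtw} for one sphere. Put $n=2d-1$.

\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Over a linear sphere $S(V)=S^n$, complex bundles of rank $d$ are in the stable range. A suitable \emph{virtual} representation $W$ of dimension $d$ therefore defines an equivariant vector bundle, whose sphere bundle is $S^n\times S^n$ with a free action (Section \ref{sec:models}). This proves Theorem B.
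\item Condition (3) provides such pairs $(V,W)$ for the Sylow subgroups of $G$, compatible with conjugation in $G$ (Section \ref{sec:reps}).
\item We assemble these actions into a smooth fibre bundle $S^n\times S^n\to X\to BG$. The space $X$ is a finite Poincar\'e complex, and the bundle structure gives it a preferred normal invariant (Section \ref{sec:bundle}).
\item For a $2$-hyperelementary subgroup $\Lambda$, the covering $X_\Lambda$ is either homotopy equivalent to a closed manifold, or Poincar\'e bordant over $B\Lambda$ to one of its own coverings of odd prime degree (Section \ref{sec:hyper}).
\item Induction then shows that the surgery obstruction vanishes (Section \ref{sec:surgery}).
\end{enumerate}

Step (i) is a variant of the Stiefel manifold construction of \cite{adu} and of the bundle construction of \cite{unlu-yalcin}. There the fibre is enlarged by Whitney sums; using virtual representations lets us keep the two dimensions equal. The idea of assembling Sylow representations one prime at a time is taken from \cite{adem-smith} and \cite{jackson}. The bordism in step (iv) replaces any calculation of surgery obstruction groups.

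\section{The $k$-invariants of a free action}\label{sec:nec}

Let $E=\cy p\times\cy p$, and let $R=\bF_p[x,y]$ be the quotient of $H^*(E;\bF_p)$ by its nilradical. We grade $R$ by polynomial degree and evaluate its elements at the points of $E$. The Steenrod powers $P^j$ (meaning $Sq^j$ if $p=2$) act on $R$, and $P^1=x^p\partial_x+y^p\partial_y$.

\begin{lemma}\label{lem:steenrod}
Let $A\leq GL(E)$ be transitive on the lines of $E$. There are no coprime $A$-invariant forms $f_1,f_2\in R$, of the same degree $m\geq1$, such that the ideal $(f_1,f_2)$ is closed under all the $P^j$.
\end{lemma}

\begin{proof}
Take such a pair with $m$ minimal. For $0\neq v\in E$, the point $[f_1(v):f_2(v)]$ of the projective line is defined, and by transitivity it does not depend on $v$. After a linear change of the pair, $f_1$ vanishes on all $p+1$ lines and $f_2$ vanishes on none. In particular $m\geq p+1$.

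Write $P^1f_i=a_{i1}f_1+a_{i2}f_2$, with forms $a_{ij}$ of degree $p-1$. These are unique, since $p-1<m$ and the $f_i$ are coprime, so they are invariant. An invariant form $a$ of degree $p-1$ takes a constant value $c$ on $E\setminus 0$. Every monomial of degree $p-1$ has sum zero over $E$, so $(p^2-1)c=0$ and $c=0$. Thus $a$ vanishes on $p+1$ lines, and $a=0$. Therefore $P^1f_1=P^1f_2=0$.

Euler's identity gives $(P^1f_2)(v)=mf_2(v)$ for $v\in E$, so $p$ divides $m$. Now $f_i$ is killed by both $x\partial_x+y\partial_y$ and $x^p\partial_x+y^p\partial_y$, hence by $\partial_x$ and $\partial_y$. So $f_i=g_i^p$, where $g_1,g_2$ are coprime and invariant. The ring $R$ is free over its subring $R^p$ of $p$-th powers, on a basis containing $1$. Hence
$$(P^jg_i)^p=P^{pj}f_i\in (g_1^p,g_2^p)R\cap R^p=(g_1^p,g_2^p)R^p .$$
Thus $P^jg_i\in(g_1,g_2)$, contradicting the minimality of $m$.
\end{proof}

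\begin{proposition}\label{prop:nec}
In Theorem A, condition \textup{(2)} implies condition \textup{(3)}.
\end{proposition}

\begin{proof}
Let $Y$ be the given complex. We have $\rank G\leq 2$ by \cite{heller}. Let $E\cong\cy p\times\cy p$ be a subgroup. Then $n$ is odd, by the Lefschetz formula. In the mod $p$ spectral sequence of $Y\to Y/E\to BE$, a basis of $H^n(Y;\bF_p)$ transgresses to classes $\theta_1,\theta_2\in H^{n+1}(E;\bF_p)$. These are restricted from $G$, so they are $N_G(E)$-invariant.

If both classes were nilpotent, they would restrict to zero on a subgroup $H$ of order $p$. The spectral sequence for $Y/H$ would then collapse, which is impossible as $Y/H$ is finite. So some $\theta_i$ has non-zero image in $R$, and is therefore not a zero divisor. It follows that $d_{n+1}$ is injective on the top row, and that the kernel of $H^*(E;\bF_p)\to H^*(Y/E;\bF_p)$ is $(\theta_1,\theta_2)$. This ideal has finite codimension and is closed under the Steenrod powers. The same holds for its image $(f_1,f_2)$ in $R$, so $f_1$ and $f_2$ are coprime. By Lemma \ref{lem:steenrod}, $E$ is not transitive.
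\end{proof}

\section{Smooth models $M(V,W)$}\label{sec:models}

\subsection{Construction of the models}
Let $\Lambda$ be a finite group, $V$ a representation of dimension $d\geq2$, and $W$ a virtual representation of dimension $d$. Put $n=2d-1$.

\begin{definition}
The pair $(V,W)$ is \emph{admissible} if
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item each non-trivial isotropy group of $S(V)$ has exactly one subgroup of prime order;
\item if $H\leq\Lambda$ has prime order and $V^H\neq0$, then $W$ is genuine on $N_\Lambda(H)$ and $W^H=0$.
\end{enumerate}
\end{definition}

Admissibility passes to subgroups and to the multiples $(rV,rW)$. By (a), the singular set of $S(V)$ is the disjoint union of the spheres $S(V^H)$, with $H$ of prime order.

Write $W=U'-U$, and let $\St$ be the Stiefel manifold of linear isometric embeddings $U\to U'$, with the conjugation action of $\Lambda$. It is $2d$-connected. If $W$ is genuine on a subgroup $J$, then $\St^J$ is a non-empty product of complex Stiefel manifolds, so it is connected. Call a $\Lambda$-map $f\colon S(V)\to\St$ \emph{standard} if it is $\Lambda$-homotopic to a map which is constant on each of the spheres $S(V^H)$. For $f$ smooth, put
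$$M(V,W)=\{(y,u)\in S(V)\times S(U')\mid u\perp f(y)U\}.$$

\begin{proposition}\label{prop:model}
If $(V,W)$ is admissible, then a smooth standard map exists and is unique up to $\Lambda$-homotopy. The manifold $M(V,W)$ is diffeomorphic to $S^n\times S^n$, and $\Lambda$ acts freely on it.
\end{proposition}

\begin{proof}
Choose a point of $\St^{N_\Lambda(H)}$ for one $H$ in each conjugacy class occurring in (b). This defines a $\Lambda$-map on the singular set, and any two choices are $\Lambda$-homotopic. The remaining cells of $S(V)$ are free and of dimension at most $2d-1$, so both maps and homotopies extend over them. Equivariant approximation makes the map smooth.

The spaces $\xi_y=(f(y)U)^\perp$ form a smooth $\Lambda$-vector bundle $\xi$ of rank $d$, and $M(V,W)=S(\xi)$. If we forget the action, $f$ is null-homotopic and $\xi$ is trivial. If a subgroup $H$ of prime order fixes $y$, then $\xi_y\cong\Res_HW$, so $H$ fixes no point of $S(\xi_y)$.
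\end{proof}

A standard map remains standard for each subgroup. If $W$ is genuine on $\Lambda$, then a constant map is standard, and it gives $S(V)\times S(W)$.

\subsection{Actions on $S^{2pr-1}\times S^{2pr-1}$}

\begin{proof}[The proof of Theorem B]
Let $G=C\times P$, and let $A$ be an abelian normal subgroup of index $p$. The centre $Z(G)$ is cyclic, and it equals $C_A(g)$ for each $g\notin A$. Let $Z\leq Z(G)$ have order $p$, and put $E=\{g\in A\mid g^p=1\}$. Then $E\cap Z(G)=Z$ and $|E/Z|\leq p$. So we can choose linear characters $\lambda$, $\mu$ of $A$ such that $\lambda$ is faithful on $Z(G)$, $\mu$ is trivial on $Z(G)$, and $E\cap\ker\mu=Z$. Let $\chi$ be a linear character of $G$ with kernel $A$. Define
$$V=\Ind_A^G\lambda,\qquad W=\Ind_A^G\mu+\chi-1 .$$
Both have dimension $p$.

The centre acts freely on $S(V)$, and every subgroup $\cy p\times\cy p$ contains $Z$. So the isotropy groups are $p$-groups of rank at most one, and (a) holds.

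Let $H$ be a non-central subgroup of order $p$. If $H\leq A$, then $N_G(H)=A$. On this group $W$ is the sum of the conjugates of $\mu$, each of which is non-trivial on $H$. If $H\not\leq A$, then $N_G(H)=H\times Z(G)$. By Mackey's formula, $\Ind_A^G\mu$ restricts on this group to $1+\chi+\dots+\chi^{p-1}$. So $W$ restricts to $\chi+(\chi+\dots+\chi^{p-1})$. This proves (b), and we apply Proposition \ref{prop:model} to $(rV,rW)$.

Finally, in $P(k)$ and $B(k,\epsilon)$ the subgroup $\la b,c\ra$ is abelian of index $p$, and the centres are $\la c\ra$ and $\la c^p\ra$ respectively.
\end{proof}

\section{Subgroups and representations of $G$}\label{sec:reps}

From now on $G$ satisfies condition (3) of Theorem A.

\subsection{Subgroups of prime order}
Let $p$ divide $|G|$. Fix a Sylow $p$-subgroup $P$, let $\Omega$ be the group of central elements of $P$ of order dividing $p$, and put $N_p=N_G(\Omega)$. Fix a subgroup of order $p$ in $\Omega$. Its $G$-conjugates are called \emph{red}, and all other subgroups of order $p$ are called \emph{blue}. An element of order $p$ has the colour of the subgroup it generates. Since $\rank G\leq2$, every subgroup $\cy p\times\cy p$ of $P$ contains $\Omega$.

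\begin{lemma}\label{lem:colour}
Let $\ell$ be the number of red subgroups of $P$.
\begin{enumerate}
\item $\Omega$ is the only $G$-conjugate of $\Omega$ in $P$, and it contains all the red subgroups of $P$.
\item $1\leq\ell\leq p$, and $\ell=1$ if $|\Omega|=p$ or $p=2$. Every subgroup $\cy p\times\cy p$ of $G$ has exactly $\ell$ red subgroups.
\item The map $BN_p\to BG$ is a $\bZ_{(p)}$-homology equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|\Omega|=p^2$. Then $\Omega$ contains every element of order $p$ in $P$, which gives (1). By Burnside's fusion lemma, the red subgroups of $\Omega$ form one orbit of $N_G(P)$. Since $\Omega$ is not transitive, $\ell\leq p$. The group $N_G(P)$ acts on $\Omega$ through a group of order prime to $p$, so $\ell=1$ if $p=2$.

Suppose that $|\Omega|=p$, and that $\Omega'\neq\Omega$ is a conjugate of $\Omega$ in $P$. Then $E=\Omega\Omega'$ has rank two and is not central in $P$. It is characteristic in $C_P(E)$, since it contains all the elements of order $p$ in that group. Normalizers grow in $p$-groups, so $N_P(E)\neq C_P(E)$. Hence $N_P(E)$ permutes transitively the $p$ lines of $E$ other than $\Omega$. Now choose a Sylow $p$-subgroup of $C_G(\Omega')$ containing $E$. It is a Sylow subgroup of $G$, and the same argument shows that $N_G(E)$ has an orbit containing all the lines other than $\Omega'$. As there are at least three lines, $E$ is transitive. This contradiction completes the proof of (1) and (2).

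Part (3) is a theorem of Swan \cite{swan}; here is the argument. If $A$ and $A^g$ lie in $P$, then $\Omega$ and $\Omega^g$ centralize $A^g$. Choose $c\in C_G(A^g)$ so that $\Omega$ and $\Omega^{gc}$ generate a $p$-group. By (1), $gc\in N_p$. Thus $G$ and $N_p$ have the same stable elements in the cohomology of $P$.
\end{proof}

\subsection{The representations $V_p$ and $W_p$}
Put $m=p+1-\ell$. Define class functions $v_p,w_p\colon G\to\bQ$ by the following table.
$$\renewcommand{\arraystretch}{1.7}
\begin{array}{c|cccc}
 & \ 1\ & \text{red of order }p&\text{blue of order }p&\text{all other elements}\\ \hline
v_p&1&-\frac1{p-1}&\frac{\ell-1}{m(p-1)}&0\\
w_p&1&\frac{m-1}{\ell(p-1)}&-\frac1{p-1}&0
\end{array}$$
On a subgroup $\cy p\times\cy p$, the function $v_p$ is the average of the $m(p-1)$ characters with blue kernel, and $w_p$ is the average of the $\ell(p-1)$ characters with red kernel. Both functions are also non-negative combinations of characters on each subgroup $H$ of order $p$. The mean of $v_p$ over $H$ is zero if $H$ is red and positive if $H$ is blue. For $w_p$ the opposite holds.

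We call a function on $G$ \emph{basic} if it is some $v_p$ or $w_p$, or has the form
$$g\mapsto\prod_{p\,\mid\,|G|}u_p(g_p),\qquad u_p\in\{v_p,w_p\},$$
where $g_p$ is the $p$-part of $g$. A basic function $u$ is rational, satisfies $|u|\leq1$, and $u(g)$ depends only on the conjugacy class of $\la g\ra$. So there is an integer $d_0\geq 1$ such that $d_0u$ is a virtual character of $G$ for every basic $u$. Let $k\geq2$ be any common multiple of the orders of the finite groups $\widetilde K_0(\bZ\Lambda)$, for $\Lambda\leq G$. We fix
$$d=kd_0,\qquad n=2d-1 .$$
Let $V_p$ and $W_p$ be the virtual representations of $G$ with characters $dv_p$ and $dw_p$.

\begin{lemma}\label{lem:genuine}
Let $u$ be basic and let $\Lambda\leq G$. If $u|_\Lambda$ is supported in an abelian subgroup $A\leq\Lambda$ of square-free exponent, then $d_0u$ is genuine on $\Lambda$.
\end{lemma}

\begin{proof}
By the remarks above, $u|_A$ is a non-negative combination of characters. So for each character $\psi$ of $\Lambda$ we have $\la u,\psi\ra_\Lambda=[\Lambda:A]^{-1}\la u,\psi\ra_A\geq0$.
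\end{proof}

\begin{lemma}\label{lem:sylow}
Let $N=N_p$. Then $V_p$ is genuine on $N$, and no subgroup $\cy p\times\cy p$ of $N$ fixes a point of $S(V_p)$. For each blue subgroup $H\leq N$ of order $p$, $W_p$ is genuine on $N_N(H)$. The pair $(V_p,W_p)$ is admissible for every $p$-subgroup of $G$.
\end{lemma}

\begin{proof}
Each $p$-element of $N$ is $N$-conjugate into $P$, and so centralizes $\Omega$. The function $v_p|_P$ is supported in $\Omega$: either $\ell=1$ and $v_p$ vanishes on blue elements, or $\Omega$ contains all the elements of order $p$. Hence $v_p|_N$ is supported in $\Omega$, and Lemma \ref{lem:genuine} applies. Red subgroups act freely on $S(V_p)$, and every $\cy p\times\cy p$ contains one.

If $H\leq N$ is blue, then $H\Omega\cong\cy p\times\cy p$. An element of order $p$ in $N_N(H)$ centralizes $H\Omega$, so it lies in $H\Omega$. Thus Lemma \ref{lem:genuine} applies to $w_p$ on $N_N(H)$. Since $W_p^H=0$, the pair is admissible for $P$, and hence for all conjugates of subgroups of $P$.
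\end{proof}

\section{The space $X$ and the bundle data}\label{sec:bundle}

\subsection{Localization}
We use localization of simply connected spaces and its fibrewise version (see \cite{bousfield-kan}). The image of $x\in[B\Lambda,T]$ in $[B\Lambda,T_{(p)}]$ is called the \emph{$p$-component} of $x$.

\begin{lemma}\label{lem:local}
Let $\Lambda$ be a finite group, and let $T$ be a simply connected space with finitely generated homotopy groups.
\begin{enumerate}
\item The map $[B\Lambda,T]\to\prod_p[B\Lambda,T_{(p)}]$ is bijective. The factors with $p\nmid|\Lambda|$ are trivial.
\item A $\bZ_{(p)}$-homology equivalence $B\Lambda'\to B\Lambda$ induces a bijection on $[-,T_{(p)}]$.
\item If $\Lambda$ has a normal Sylow $p$-subgroup $P$, then $[B\Lambda,T_{(p)}]\to[BP,T_{(p)}]$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\bZ_{(p)}$-homology equivalence induces an equivalence on the pointed mapping spaces $\Map_*(-,T_{(p)})$, which gives (2). The space $T$ is the homotopy fibre product over $T_\bQ$ of $T[1/|\Lambda|]$ and the $T_{(p)}$ with $p$ dividing $|\Lambda|$. The spaces of pointed maps from $B\Lambda$ to $T_\bQ$ and to $T[1/|\Lambda|]$ are contractible. This gives (1).

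For (3), write $\Lambda=P\rtimes C$ and let $T'$ be a Postnikov stage of $T_{(p)}$. Since $\Map_*(BC,T')$ is contractible,
$$\Map_*(B\Lambda,T')\simeq\Map_*(B\Lambda/BC,T')\simeq\Map_*(BP,T')^{hC}.$$
Each component of $\Map_*(BP,T')$ has finitely many non-zero homotopy groups, all finite $p$-groups. So any two homotopy fixed points in one component are homotopic. This follows from the Schur--Zassenhaus theorem for $\pi_1$, and from $H^i(C;\pi_i)=0$ for $i\geq2$. Thus (3) holds for $T'$. The groups $\pi_1\Map_*(B\Lambda,T')$ are finite, so there is no $\lim^1$ term, and (3) holds for $T_{(p)}$.
\end{proof}

Suppose that $T$ carries a fibration with fibre $F=S^n\times S^n$. Its fibrewise $p$-localization is classified by a map to $B\Aut_0(F_{(p)})$, where $\Aut_0$ denotes the self-maps homotopic to the identity. This space is simply connected and $p$-local, so the map factors through $T_{(p)}$. Therefore, if two maps $B\Lambda\to T$ have the same $p$-component, the induced fibrations have equivalent fibrewise $p$-localizations, by an equivalence which is the identity on the homology of the fibre.

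\subsection{A classifying space}
Let $U$ be the sum of $d$ copies of the regular representation of $G$, and put $a=\dim U$. Let $\St$ be the space of isometric embeddings $\bC^a\to\bC^{a+d}$, and let $\cM$ be the space of smooth maps $S(\bC^d)\to\St$. The group $\cU=U(d)\times U(a)\times U(a+d)$ acts on $\cM$, and we define
$$\cB=E\cU\times_\cU\cM .$$
Since $\St$ is $(n+1)$-connected, $\cM$ and $\cB$ are simply connected. Their homotopy groups are finitely generated.

Each $f\in\cM$ defines a manifold $\{(y,u)\mid u\perp f(y)\bC^a\}\cong S^n\times S^n$, as in Section \ref{sec:models}. These manifolds form a $\cU$-equivariant bundle over $\cM$, and hence a smooth bundle over $\cB$, that is, a bundle whose structure group consists of diffeomorphisms. We orient the fibres and identify their $n$-th homology with $\bZ^2$, using the product structure for constant $f$.

For $\Lambda\leq G$ and $x\in[B\Lambda,\cB]$, let $X(x)\to B\Lambda$ be the induced smooth bundle. By construction it is an iterated sphere bundle
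\begin{equation}\label{eq:tower}
X(x)=S(\xi)\to S(\alpha)\to B\Lambda ,
\end{equation}
where $\alpha$ and $\xi$ have rank $d$, and $\xi$ is stably pulled back from $B\Lambda$. We will use two kinds of classes.

\smallskip
\noindent$\bullet$ Let $(V,W)$ be an admissible pair of dimension $d$ for $\Lambda$, such that the character of $W$ has absolute value at most $d$. Then $U'=U+W$ is genuine. The representations $V,U,U'$ give a homomorphism $\Lambda\to\cU$, and a standard map is a fixed point in $\cM$. We obtain a class $[V,W]\in[B\Lambda,\cB]$, whose bundle is the Borel construction on $M(V,W)$. By Proposition \ref{prop:model} this class is well defined, and it is compatible with restriction and conjugation.

\smallskip
\noindent$\bullet$ The constant map with value $\bC^a\subset\bC^a\oplus\bC^d$ is fixed by $U(d)\times U(a)\times U(d)$. So two bundles $\alpha,\beta$ of rank $d$ over $B\Lambda$, together with $U$, define a class $[\alpha,\beta]\in[B\Lambda,\cB]$. Its bundle is $S(\alpha)\times_{B\Lambda}S(\beta)$. We use the same notation for representations, and the two definitions agree when both apply.

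\begin{proposition}\label{prop:global}
There is a class $x\in[BG,\cB]$ which restricts to $[V_p,W_p]$ on every $p$-subgroup of $G$, for each $p$ dividing $|G|$. The Euler class of the associated bundle $\alpha$ is $\theta^k$, for some $\theta\in H^{2d_0}(G;\bZ)$.
\end{proposition}

\begin{proof}
Fix $p$, and put $N=N_p$ and $Y=S(V_p)$. The representations $V_p$, $U$ and $U+W_p$ give a homomorphism $N\to\cU$. Let $Y_0$ be the abstract disjoint union of the spheres $Y^H$, over the blue subgroups $H\leq N$ of order $p$. It has a natural $N$-map to $Y$. By Lemma \ref{lem:sylow}, there is an $N$-map $f_0\colon Y_0\to\St$ which is constant on each sphere.

Let $Y_1\subset Y_0$ be the union of the spheres with $H\leq P$. Then $Y_1$ is the singular set of the $P$-action on $Y$. Moreover $P$ acts freely on $Y_0\setminus Y_1$. Indeed, if $H'\leq P$ has order $p$ and fixes a point in the sphere indexed by $H\not\leq P$, then $H'$ normalizes $H$, and $HH'\cong\cy p\times\cy p$ fixes a point of $Y$. This contradicts Lemma \ref{lem:sylow}.

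It follows that the Borel cohomology groups $H^i_P(Y,Y_1)$ and $H^i_P(Y_0,Y_1)$ vanish for $i>n$, with any coefficients. The exact sequence of the triple and the transfer give
$$H^i_N(Y,Y_0;A)=0\qquad(i>n+1)$$
for every $\bZ_{(p)}N$-module $A$. Here we replace $Y$ by the mapping cylinder of $Y_0\to Y$.

Consider the bundle over $EN\times_NY$ with fibre $\St$, and localize it fibrewise at $p$. The fibre is $(n+1)$-connected, so the section given by $f_0$ over $EN\times_NY_0$ extends to a section $s$. Over $EP\times_PY$, the section $s$ is homotopic to the one given by a standard map, because we may take the two to agree over $Y_1$.

Localization commutes with $\Map(S^n,-)$ here, so $s$ is a lift of $BN\to B\cU$ to the fibrewise localization of $\cB\to B\cU$. It therefore gives a class in $[BN,\cB_{(p)}]$, whose restriction to $P$ is the $p$-component of $[V_p,W_p]$. By Lemmas \ref{lem:colour}(3) and \ref{lem:local}, these classes extend to $G$ and are the components of a class $x$ with the required restrictions.

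On $N_p$ the representation $V_p$ is a $k$-fold multiple, so the $p$-primary part of $e(\alpha)$ is the $k$-th power of a $p$-primary class $\theta_p$. Take $\theta=\sum_p\theta_p$.
\end{proof}

We fix this class $x$, and write $X=X(x)$ and $X_\Lambda=X(x|_\Lambda)$. Thus $\pi_1(X)=G$, the space $X_\Lambda$ is the covering belonging to $\Lambda$, and $G$ acts trivially on the homology of $\widetilde X\simeq S^n\times S^n$.

\subsection{The finiteness obstruction}
We work in the bounded derived category of finitely generated $\bZ\Lambda$-modules, with the derived tensor product over $\bZ$. A complex is \emph{perfect} if it is equivalent to a finite projective complex. A class $\theta\in H^{2j}(\Lambda;\bZ)$ is a morphism $\bZ\to\bZ[2j]$, and we denote its fibre by $C(\theta)$. These are the complexes of Benson and Carlson \cite{benson-carlson}.

\begin{lemma}\label{lem:finite}
Let $\Lambda\leq G$ and $\theta\in H^{2d_0}(\Lambda;\bZ)$, and let $D$ be a complex. If $C(\theta^k)\otimes D$ is perfect over each Sylow subgroup of $\Lambda$, then it is equivalent to a finite free $\bZ\Lambda$-complex.
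\end{lemma}

\begin{proof}
A high syzygy of $C(\theta^k)\otimes D$ is a lattice which is projective over each Sylow subgroup, hence projective. So the complex is perfect. This says that $\theta^k\otimes D$ is invertible in the Verdier quotient by the perfect complexes. Then $\theta\otimes D$ is invertible there, so $C(\theta)\otimes D$ is perfect. The triangles
$$C(\theta)\to C(\theta^{i+1})\to C(\theta^i)[2d_0]$$
give $[C(\theta^k)\otimes D]=k[C(\theta)\otimes D]=0$ in $\widetilde K_0(\bZ\Lambda)$.
\end{proof}

\begin{proposition}\label{prop:finite}
The space $X$ has the homotopy type of a finite complex.
\end{proposition}

\begin{proof}
In \eqref{eq:tower}, the class $e(\xi)=c_d(\xi)$ is pulled back from a class $\theta'\in H^{2d}(G;\bZ)$. The two Gysin triangles give $C_*(\widetilde X)\simeq C(\theta^k)\otimes C(\theta')$. For a Sylow $p$-subgroup $P$, the space $X_P\simeq M(V_p,W_p)/P$ is finite. By Lemma \ref{lem:finite}, $C_*(\widetilde X)$ is equivalent to a finite free complex, and Wall's criterion \cite{wall-finite} applies.
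\end{proof}

\subsection{The normal invariant}
The next lemma uses the norm map in the manner of Klein \cite{klein}. Recall that for a spectrum $T$ with an action of a finite group $\Lambda$, the norm $T_{h\Lambda}\to T^{h\Lambda}$ carries transfer to restriction. It is an equivalence if $T$ is built from finitely many free cells.

\begin{lemma}\label{lem:normal}
Let $F\to Y\to B\Lambda$ be an oriented smooth bundle with compact fibre. Assume that $F$ and the components of $\partial F$ are simply connected, and that $Y$ and its fibrewise boundary $\partial Y$ have the homotopy types of finite complexes. Then $(Y,\partial Y)$ is a finite oriented Poincar\'e pair of dimension $\dim F$, with a preferred class of smooth degree one normal maps. This class is compatible with passing to coverings. If $F$ is closed and $Y$ is the Borel construction of a free smooth action, it is the class of the homotopy equivalence $F/\Lambda\to Y$.
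\end{lemma}

\begin{proof}
Let $\nu$ be the negative of the vertical tangent bundle, and let $T$ be the Thom spectrum of $\nu$ over the universal covering of $(Y,\partial Y)$. The fibrewise Pontrjagin--Thom collapse is an element of $\pi_0(T^{h\Lambda})$. By the finiteness assumption, it is the norm of a unique element $\rho\in\pi_0(T_{h\Lambda})$, and $T_{h\Lambda}$ is the Thom spectrum of $\nu$ over $(Y,\partial Y)$. The transfer of $\rho$ to a covering is the corresponding element for that covering.

In particular, the class in $H_{\dim F}(Y,\partial Y)$ determined by $\rho$ transfers to the fundamental class of $F$. Cap product with it, using coefficients $\bZ\Lambda$, is Poincar\'e duality for $F$, and the same holds on the boundary. So $(Y,\partial Y)$ is a Poincar\'e pair, and transversality applied to $\rho$ gives a degree one normal map.

For a free action, embed $F$ equivariantly over $F/\Lambda$ in the product of $F/\Lambda$ with a representation. The equivariant collapse for $F$ is then the collapse for $F/\Lambda$, followed by the collapse for this embedding. The latter defines the norm map, which proves the last statement.
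\end{proof}

\section{The hyperelementary coverings of $X$}\label{sec:hyper}

In this section $\Lambda=K\rtimes Q$ is a subgroup of $G$, where $K$ is cyclic of odd order and $Q$ is a $2$-group. We write $K_p$ for the Sylow $p$-subgroup of $K$.

If $p$ divides $|K|$, then $\Lambda$ has a unique subgroup $H_p$ of order $p$. So $V_p$ and $W_p$ are both genuine on $\Lambda$, by Lemma \ref{lem:genuine}. According to the colour of $H_p$, we rename them $V'_p$ and $W'_p$ in such a way that $K_p$ acts freely on $S(V'_p)$, while $W'_p$ has non-zero $\Lambda$-fixed vectors. Their characters are denoted $dv'_p$ and $dw'_p$. Since $W'_p$ is a $k$-fold multiple, $\dim (W'_p)^\Lambda\geq2$.

\subsection{Interchanging the spheres at odd primes}
The following argument is of the kind used by Zabrodsky \cite{zabrodsky} to study the genus of a space.

\begin{lemma}\label{lem:genus}
Let $Y,Y'\to B\Lambda$ be fibrations with fibre $S^n\times S^n$, with $H_n$ of each fibre identified with the trivial module $\bZ^2$. Suppose that $Y$ is a finite complex. Suppose that for every prime $p$, the fibrewise localizations $Y_{(p)}$ and $Y'_{(p)}$ are equivalent over $B\Lambda$, by a map inducing a matrix $g_p\in SL_2(\bZ)$ on $H_n$. Then $Y\simeq Y'$ over $B\Lambda$, by a map preserving the orientation of the fibre.
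\end{lemma}

\begin{proof}
Let $Y'\to B\to B\Lambda$ be the first Moore--Postnikov stage, so that $B\to B\Lambda$ is a principal $K(\bZ^2,n)$-fibration. Since $n$ is odd, the fibre $\Phi$ of $Y'\to B$ has finite homotopy groups. Let $\cP$ be the finite set of primes which divide $|\Lambda|$ or some $|\pi_i\Phi|$ with $i\leq\dim Y$. The map $\Phi\to\prod_{p\in\cP}\Phi_{(p)}$ is an isomorphism on homotopy groups in this range. So a map $Y\to B$ lifts to $Y'$ if, for each $p\in\cP$, the composite $Y\to B_{(p)}$ lifts to $Y'_{(p)}$.

The homotopy classes of maps $Y\to B_{(p)}$ over $B\Lambda$ form a torsor under $H^n(Y;\bZ_{(p)}^2)$. Let $h_p$ be the class coming from the given equivalence. We claim that, for $j$ large, $h_p+p^j\varepsilon$ lifts to $Y'_{(p)}$ for every $\varepsilon\in H^n(Y;\bZ_{(p)}^2)$.

To see this, put $\cK=K(\bZ_{(p)}^2,n)$, with fundamental class $\iota$, and consider
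$$h_p+p^j\iota\colon Y\times\cK\to B_{(p)}.$$
A lift is given on $Y\times\ast$. Suppose that it has been extended over $Y\times \cK$ up to some stage of the Moore--Postnikov tower. The next obstruction lies in a group $H^*(Y\times\cK,Y\times\ast;A)$, where $A$ is a $\Lambda$-module which is a finite $p$-group. Multiplication by $p$ on $\cK$ induces zero on $\widetilde H^*(\cK;\bF_p)$, since this ring is generated by Steenrod operations on classes of degree $n$. By the K\"unneth formula and induction on $|A|$, it acts nilpotently on the obstruction group. So increasing $j$ kills the obstruction. After finitely many steps we have passed all the stages up to $\dim Y$. Composing with $(1,\varepsilon)\colon Y\to Y\times\cK$ proves the claim. Fix one $j$ which works for all $p\in\cP$.

Reduction of $SL_2(\bZ)$ modulo any integer is surjective. So we can choose $g\in SL_2(\bZ)$ with $g\equiv g_p$ modulo $p^j|\Lambda|\bZ_{(p)}$ for all $p\in\cP$. Then $g$ carries the first $k$-invariant of $Y$ to that of $Y'$, so it is induced by a map $h\colon Y\to B$ over $B\Lambda$. Consider the exact sequence
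$$0\to H^n(\Lambda;\bZ_{(p)}^2)\to H^n(Y;\bZ_{(p)}^2)\to M_2(\bZ_{(p)})\to H^{n+1}(\Lambda;\bZ_{(p)}^2).$$
The difference $h-h_p$ maps to $g-g_p$, and $|\Lambda|$ kills the last group. Hence $h-h_p=p^j\varepsilon_p+\tau_p$, where $\tau_p$ lies in the $p$-primary part of $H^n(\Lambda;\bZ^2)$. By the claim, $h-\sum_p\tau_p$ lifts to a map $Y\to Y'$. This map induces $g$ on $H_n$ of the fibre, and therefore has degree one on the fibre and is an equivalence.
\end{proof}

\begin{proposition}\label{prop:swap}
Let $x'\in[B\Lambda,\cB]$ satisfy $x'|_Q=x|_Q$. Suppose that, for each $p$ dividing $|K|$, the restriction of $x'$ to $K_p$ is $[V_p,W_p]$ or $[W_p,V_p]$. Then $X_\Lambda\simeq X(x')$ over $B\Lambda$, preserving orientations.
\end{proposition}

\begin{proof}
We apply Lemmas \ref{lem:local} and \ref{lem:genus}. The map $BQ\to B\Lambda$ is a $\bZ_{(2)}$-homology equivalence, so $x'$ and $x|_\Lambda$ have the same $p$-component whenever $p\nmid|K|$. If $p$ divides $|K|$, Lemma \ref{lem:local}(3) shows that $x|_\Lambda$ has the $p$-component of the class $[V_p,W_p]$ over $B\Lambda$, and that $x'$ has the $p$-component of $[V_p,W_p]$ or of $[W_p,V_p]$.

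When the components agree, take $g_p=1$. Otherwise use the $\Lambda$-map
$$S(V_p)\times S(W_p)\to S(W_p)\times S(V_p)$$
which interchanges the factors and reflects $W'_p$ in the real hyperplane orthogonal to a $\Lambda$-fixed vector. Its matrix lies in $SL_2(\bZ)$.
\end{proof}

\subsection{The coverings which are manifolds}
By Lemma \ref{lem:colour}, $Q$ has at most one red involution. Let $Z$ be the subgroup it generates, or the trivial group if there is none. Then $Z$ is central in $Q$.

\begin{proposition}\label{prop:central}
If $Z$ centralizes $K$, then $X_\Lambda$ is homotopy equivalent to a closed smooth manifold.
\end{proposition}

\begin{proof}
The group $Z$ is central in $\Lambda$ and contains all the red involutions of $\Lambda$. Let $K_0$ be the product of the groups $H_p$. Define virtual representations $V$ and $W$ of $\Lambda$ by the characters
$$\chi_V(g)=d\,v_2(g_2)\prod_{p\,\mid\,|K|}v'_p(g_p),\qquad
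\chi_W(g)=d\,w_2(g_2)\prod_{p\,\mid\,|K|}w'_p(g_p),$$
omitting the factors at $2$ if $|G|$ is odd. These are $d$ times the restrictions of basic functions.

The function $v_2$ vanishes on blue involutions. So $\chi_V$ is supported in $Z\times K_0$, and $V$ is genuine by Lemma \ref{lem:genuine}. The groups $Z$ and $H_p$ act freely on $S(V)$. Thus each isotropy group is a $2$-group without red involutions. It has rank at most one by Lemma \ref{lem:colour}(2), which gives (a).

Let $t\in\Lambda$ be a blue involution. Every four-group in $\Lambda$ contains a red involution, so all the involutions of $C_\Lambda(t)$ lie in $\la t\ra Z$. Hence the restriction of $\chi_W$ to $C_\Lambda(t)$ is supported in the abelian group $\la t\ra Z\times C_{K_0}(t)$, and it is genuine. Also $\chi_W(t)=-d$. This gives (b).

So $(V,W)$ is admissible. The class $[V,W]$ restricts to $x|_Q$ on $Q$, and to $[V'_p,W'_p]$ on $K_p$. By Proposition \ref{prop:swap}, $X_\Lambda\simeq M(V,W)/\Lambda$.
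\end{proof}

\subsection{The construction of the bordism}
Suppose now that $Z=\la z\ra$ does not centralize $K$. Then $z$ inverts $K_q$ for some prime $q$ dividing $|K|$. Let $K'\leq K$ have index $q$, and put
$$\Lambda'=K'\rtimes Q,\qquad \Delta=\Lambda/\Lambda'\cong\cy q .$$
The group $\Lambda$ acts on $\Delta$ through an affine group $\bar\Lambda=\cy q\rtimes C$, where $C\leq(\cy q)^\times$ is the image of $Q$. The group $C$ is cyclic and acts freely on $\Delta\setminus0$, and $z$ maps to $-1\in C$.

The kernel of $Q\to C$ has no red involution, so it has at most one involution. Thus all the involutions of $Q$ lie in one elementary abelian subgroup, and $V_2$ and $W_2$ are both genuine on $Q$. We regard them as representations of $\Lambda$ through $\Lambda\to Q$. By Lemma \ref{lem:local}(1), applied to $BU(d)$, there are bundles $\alpha$ and $\beta$ of rank $d$ over $B\Lambda$ with the following components.
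$$\begin{array}{c|cc}
&\text{at }2&\text{at }p\text{ dividing }|K|\\ \hline
\alpha&V_2&W'_p\\
\beta&W_2&V'_p
\end{array}$$
Put $Y=S(\beta)$ and $X'=S(\alpha)\times_{B\Lambda}Y$. Proposition \ref{prop:swap} gives $X'\simeq X_\Lambda$.

For a vector bundle $\eta$ over $B\Lambda$ or $B\bar\Lambda$, let $\cC(\eta)$ be the bundle of fibrewise embeddings of the covering space with fibre $\Delta$ into $\eta$. The fibre of $\cC(\alpha)$ is the configuration space $\Emb(\Delta,\bC^d)$. Recall that this space is $(n-1)$-connected, and that the normalized differences of the pairs of points give a map
\begin{equation}\label{eq:gauss}
\Emb(\Delta,\bC^d)\to (S^n)^{q(q-1)/2}
\end{equation}
which is an isomorphism on $\pi_n$. Both facts follow from the fibrations of Fadell and Neuwirth \cite{fadell-neuwirth}.

\begin{lemma}\label{lem:section}
The pull-back of $\cC(\alpha)$ to $Y$ has a section.
\end{lemma}

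\begin{proof}
\emph{Step 1: a $2$-local section over $B\Lambda$.} Let $\chi$ be a faithful linear character of $C$. The character of $V_2$ on $Q$ is supported in $Z$ and takes the value $-d$ at $z$. Since $\chi(z)=-1$, the character $\chi$ occurs in $V_2$, with multiplicity at least $k\geq2$. Let $\eta$ be the bundle of rank two over $B\bar\Lambda$ with $2$-component $\chi\oplus\chi$ and trivial $q$-component. Each $W'_p$ has a trivial summand of dimension two. So by Lemma \ref{lem:local}(1), the pull-back of $\eta$ is a summand of $\alpha$.

There is a $C$-equivariant embedding $\Delta\to\chi$, sending $0$ to the origin and the free orbits to circles of different radii. Thus $\cC(\eta)$ has a section over $BC$. The module $I=\ker(\bZ[\Delta]\to\bZ)$ is free over the Sylow $2$-subgroup $C$, so $I\otimes\bZ_{(2)}$ is projective over $\bZ_{(2)}\bar\Lambda$. Therefore
$$H^i(B\bar\Lambda,BC;A)\cong\Ext^{i-1}_{\bZ\bar\Lambda}(I,A)=0\qquad(i\geq2)$$
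for every $\bZ_{(2)}\bar\Lambda$-module $A$. The fibre of $\cC(\eta)$ is simply connected, so its fibrewise $2$-localization has a section over $B\bar\Lambda$. This gives a section $s$ of $\cC(\alpha)_{(2)}$ over $B\Lambda$.

\smallskip
\emph{Step 2: the first obstruction to lifting $s$.} The homotopy fibre $\Phi$ of $\cC(\alpha)\to\cC(\alpha)_{(2)}$ is $(n-2)$-connected, and its homotopy groups are odd torsion groups. The first obstruction to lifting $s$ is a class $o\in H^n(\Lambda;\pi_{n-1}\Phi)$. To prove that $o=0$, it suffices to restrict to each $K_p$.

Over $BK_p$, the bundle $\alpha$ comes from the representation $W'_p$. Since $K_p$ has odd order, we can order each two-element subset of $\Delta$ in a $K_p$-invariant way. The map \eqref{eq:gauss} then becomes a $K_p$-map to a product of copies of $S(W'_p)$, which are permuted by $K_p$. This product has a fixed point. Hence the primary obstruction to a section of $\cC(\alpha)$ over $BK_p$ vanishes, and there is a section over the $(n+1)$-skeleton. Its localization is homotopic to $s$ over the $n$-skeleton, because $H^n(K_p;A)=0$ for every $\bZ_{(2)}K_p$-module $A$. So $o$ restricts to zero on $K_p$.

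\smallskip
\emph{Step 3: the higher obstructions.} After pulling back to $Y$, the remaining obstructions lie in $H^{i+1}(Y;\pi_i\Phi)$, with $i\geq n$. For an odd prime $p$, the $p$-primary part of this group injects into the cohomology of the covering of $Y$ belonging to $K_p$. That covering is homotopy equivalent to $S(V'_p)/K_p$, or to $S^n$ if $K_p=1$. These spaces have dimension $n$, so the obstructions vanish.
\end{proof}

\begin{proposition}\label{prop:bordism}
There is a finite oriented Poincar\'e bordism over $B\Lambda$ between $X'$ and its covering $X'_{\Lambda'}$, and this bordism is the target of a degree one normal map.
\end{proposition}

\begin{proof}
Take a section as in Lemma \ref{lem:section}. By approximation and scaling, we may assume that it is smooth along the fibres of $Y\to B\Lambda$, and that it picks out $q$ points in the interior of each disc of $D(\alpha)\times_{B\Lambda}Y\to Y$. Remove small open discs with disjoint closures around these points, the radius being a continuous function on $B\Lambda$. The result is an oriented smooth bundle $\cZ\to B\Lambda$. Its fibre is the complement of $q$ open tubes of codimension $n+1\geq4$ in $D^{n+1}\times S^n$, which is simply connected. The outer boundary of $\cZ$ is $X'$. The inner boundary is the covering of $X'$ with fibre $\Delta$, which is $X'_{\Lambda'}$. Both are homotopy equivalent to finite complexes. By Lemma \ref{lem:normal}, it remains to prove the same for $\cZ$.

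The homology of a disc with holes indexed by $\Delta$, relative to its outer boundary, is $J=\bZ[\Delta]/\bZ$, concentrated in degree $n$. Cap product with the resulting Thom class in $H^n(\cZ,X';J)$ gives
$$C_*(\widetilde\cZ,\widetilde{X'})\simeq C_*(\widetilde Y)\otimes J[n]\simeq C(e(\beta))\otimes J[n].$$
Each component of $\beta$ comes from a $k$-fold multiple of a representation, so $e(\beta)$ is a $k$-th power.

This complex is perfect over $K_p$, since $K_p$ acts freely on $S(V'_p)$. Over $Q$ we have $J\cong\bZ[\Delta\setminus0]$, so it is a shift of the chain complex of $S(W_2)\times(\Delta\setminus0)$. The blue involutions act freely on the first factor, and $z$ acts freely on the second. So the complex is perfect over $Q$ as well. By Lemma \ref{lem:finite} it is equivalent to a finite free complex. Hence so is $C_*(\widetilde\cZ)$, and $\cZ$ is homotopy equivalent to a finite complex by \cite{wall-finite}.
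\end{proof}

\section{Surgery on the normal map}\label{sec:surgery}

By Proposition \ref{prop:finite} and Lemma \ref{lem:normal}, $X$ is a finite oriented Poincar\'e complex of dimension $2n\geq6$, with a preferred degree one normal map. Let $\sigma\in L^h_{2n}(\bZ G)$ be its surgery obstruction. For $\Lambda\leq G$ put
$$\cL(\Lambda)=L^h_{2n}(\bZ\Lambda)\otimes\bZ_{(2)},$$
and let $\sigma_\Lambda\in\cL(\Lambda)$ be the restriction of $\sigma$. It is the obstruction of the preferred normal map to $X_\Lambda$. We use three standard results.

\begin{enumerate}
\renewcommand{\labelenumi}{(L\arabic{enumi})}
\item The groups $\cL(\Lambda)$ form a Mackey functor, and $L^h_{2n}(\bZ G)$ injects into the product of the $\cL(\Lambda)$ over the $2$-hyperelementary subgroups $\Lambda$. This combines Dress induction \cite{dress2} with Wall's theorem that these $L$-groups have no odd torsion (see \cite[\S1]{hambleton}).
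\item The obstructions of two degree one normal maps to the same finite oriented Poincar\'e complex, with fundamental group $\Lambda$, differ by an element in the image of the assembly map $H_{2n}(B\Lambda;\mathbf L_\bullet)\to L^h_{2n}(\bZ\Lambda)$ (see \cite[\S17]{ranicki}). By the transfer, their difference in $\cL(\Lambda)$ is induced from a Sylow $2$-subgroup.
\item For a degree one normal map to a finite oriented Poincar\'e pair of dimension $2n+1$ over $B\Lambda$, the obstructions of the boundary components have sum zero in $L^h_{2n}(\bZ\Lambda)$ (see \cite[\S\S3, 9]{wallbook}).
\end{enumerate}

\begin{theorem}\label{thm:vanish}
The surgery obstruction $\sigma$ is zero.
\end{theorem}

\begin{proof}
By (L1), it is enough to show that $\sigma_\Lambda=0$ for each subgroup $\Lambda=K\rtimes Q$ as in Section \ref{sec:hyper}. We use induction on $|\Lambda|$. If $K=1$, then the smooth bundle $X_\Lambda$ is the Borel construction of a free action, by Proposition \ref{prop:global}. So $\sigma_\Lambda=0$ by Lemma \ref{lem:normal}.

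Let $K\neq1$. We claim that $\sigma_\Lambda$ is induced from a subgroup which does not contain $K$. If $Z$ centralizes $K$, then by Proposition \ref{prop:central} some normal map to $X_\Lambda$ has zero obstruction, and $\sigma_\Lambda$ is induced from $Q$ by (L2). Otherwise, Proposition \ref{prop:bordism} and (L3) give a normal map to $X'\simeq X_\Lambda$ whose obstruction is induced from $\Lambda'$. Since $Q\leq\Lambda'$, (L2) shows that $\sigma_\Lambda$ is induced from $\Lambda'$. This proves the claim.

The $2$-local Burnside ring of $\Lambda$ acts on $\cL(\Lambda)$, with $[\Lambda/H]$ acting as $\Ind_H^\Lambda\Res^\Lambda_H$. By Dress \cite{dress1}, it contains an idempotent $e$ whose mark at $H$ is $1$ if $O^2(H)=K$, and $0$ otherwise. Here $O^2(H)=H\cap K$ is the smallest normal subgroup of $2$-power index in $H$. So $e$ restricts to zero on every subgroup not containing $K$. The claim and Frobenius reciprocity give $e\sigma_\Lambda=0$. On the other hand, $1-e$ has mark zero at $\Lambda$, so it is a linear combination of the $[\Lambda/H]$ with $H\neq\Lambda$. By induction, $(1-e)\sigma_\Lambda=0$.
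\end{proof}

\begin{proof}[The proof of Theorem A]
By Proposition \ref{prop:nec}, only the implication (3)$\Rightarrow$(1) remains. By Theorem \ref{thm:vanish}, the preferred normal map is normally cobordant to a homotopy equivalence $M\to X$, where $M$ is a closed smooth manifold. The group $G$ acts freely, smoothly and homologically trivially on $\widetilde M$.

By Lemma \ref{lem:normal}, applied to the universal covering, the homotopy equivalence $\widetilde M\to\widetilde X\simeq S^n\times S^n$ is normally cobordant to the identity. Since $L_{2n+1}(\bZ)=0$, surgery turns this normal cobordism into an $h$-cobordism. Hence $\widetilde M$ is diffeomorphic to $S^n\times S^n$.

Finally, the integer $k$ of Section \ref{sec:reps} may be replaced by any positive multiple. This gives an action for every positive $n\equiv-1\pmod{2d}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adu}
A.~Adem, J.~F. Davis, and \"O.~\"Unl\"u, \emph{Fixity and free group actions on products of spheres}, Comment. Math. Helv. \textbf{79} (2004), 758--778.

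\bibitem{adem-smith}
A.~Adem and J.~H. Smith, \emph{Periodic complexes and group actions}, Ann. of Math. (2) \textbf{154} (2001), 407--435.

\bibitem{benson-carlson}
D.~J. Benson and J.~F. Carlson, \emph{Complexity and multiple complexes}, Math. Z. \textbf{195} (1987), 221--238.

\bibitem{blackburn}
N.~Blackburn, \emph{Generalizations of certain elementary theorems on $p$-groups}, Proc. London Math. Soc. (3) \textbf{11} (1961), 1--22.

\bibitem{bousfield-kan}
A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math., vol. 304, Springer, Berlin, 1972.

\bibitem{conner}
P.~E. Conner, \emph{On the action of a finite group on $S^n\times S^n$}, Ann. of Math. (2) \textbf{66} (1957), 586--588.

\bibitem{davis}
J.~F. Davis, \emph{Any finite group acts freely and homologically trivially on a product of spheres}, Proc. Amer. Math. Soc. \textbf{144} (2016), 379--386.

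\bibitem{dress1}
A.~Dress, \emph{A characterisation of solvable groups}, Math. Z. \textbf{110} (1969), 213--217.

\bibitem{dress2}
A.~Dress, \emph{Induction and structure theorems for orthogonal representations of finite groups}, Ann. of Math. (2) \textbf{102} (1975), 291--325.

\bibitem{fadell-neuwirth}
E.~Fadell and L.~Neuwirth, \emph{Configuration spaces}, Math. Scand. \textbf{10} (1962), 111--118.

\bibitem{hambleton}
I.~Hambleton, \emph{Some examples of free actions on products of spheres}, Topology \textbf{45} (2006), 735--749.

\bibitem{hu1}
I.~Hambleton and \"O.~\"Unl\"u, \emph{Examples of free actions on products of spheres}, Quart. J. Math. \textbf{60} (2009), 461--474.

\bibitem{hu2}
I.~Hambleton and \"O.~\"Unl\"u, \emph{Free actions of finite groups on $S^n\times S^n$}, Trans. Amer. Math. Soc. \textbf{362} (2010), 3289--3317.

\bibitem{heller}
A.~Heller, \emph{A note on spaces with operators}, Illinois J. Math. \textbf{3} (1959), 98--100.

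\bibitem{jackson}
M.~A. Jackson, \emph{$\mathrm{Qd}(p)$-free rank two finite groups act freely on a homotopy product of two spheres}, J. Pure Appl. Algebra \textbf{208} (2007), 821--831.

\bibitem{klein}
J.~R. Klein, \emph{The dualizing spectrum of a topological group}, Math. Ann. \textbf{319} (2001), 421--456.

\bibitem{lewis}
G.~Lewis, \emph{Free actions on $S^n\times S^n$}, Trans. Amer. Math. Soc. \textbf{132} (1968), 531--540.

\bibitem{mtw}
I.~Madsen, C.~B. Thomas, and C.~T.~C. Wall, \emph{The topological spherical space form problem. II. Existence of free actions}, Topology \textbf{15} (1976), 375--382.

\bibitem{okay-yalcin}
C.~Okay and E.~Yal\c c\i n, \emph{Dimension functions for spherical fibrations}, Algebr. Geom. Topol. \textbf{18} (2018), 3907--3941.

\bibitem{oliver}
R.~Oliver, \emph{Free compact group actions on products of spheres}, Algebraic topology, Aarhus 1978, Lecture Notes in Math., vol. 763, Springer, Berlin, 1979, pp.~539--548.

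\bibitem{ranicki}
A.~A. Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge Tracts in Math., vol. 102, Cambridge University Press, 1992.

\bibitem{swan}
R.~G. Swan, \emph{The $p$-period of a finite group}, Illinois J. Math. \textbf{4} (1960), 341--346.

\bibitem{unlu-yalcin}
\"O.~\"Unl\"u and E.~Yal\c c\i n, \emph{Fusion systems and constructing free actions on products of spheres}, Math. Z. \textbf{270} (2012), 939--959.

\bibitem{wall-finite}
C.~T.~C. Wall, \emph{Finiteness conditions for CW complexes. II}, Proc. Roy. Soc. London Ser. A \textbf{295} (1966), 129--139.

\bibitem{wallbook}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., American Mathematical Society, Providence, RI, 1999.

\bibitem{zabrodsky}
A.~Zabrodsky, \emph{On the genus of finite CW-$H$-spaces}, Comment. Math. Helv. \textbf{49} (1974), 48--64.

\end{thebibliography}
\end{document}
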